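# A heat flow proof of the sharp vertical versus horizontal inequality in the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naor and Young proved that, in the three-dimensional Heisenberg group, the $L_4$ norm of the vertical variation of a function is bounded by its horizontal variation, and that the exponent $4$ is optimal. We give short proofs of both assertions. The inequality follows from one differential inequality for the horizontal variation along an anisotropic heat flow, and it comes with an explicit constant. Optimality follows by repeatedly adding copies of one explicit oscillating function.

## 1. Introduction

On $\mathbb R^3$ let
$$X=\partial_x+\tfrac y2\,\partial_z,\qquad Y=\partial_y-\tfrac x2\,\partial_z,\qquad \nabla f=(Xf,Yf).$$
For a real function $f$ define
$$P(f)=\int_{\mathbb R^3}|\nabla f|,\qquad \omega_f(t)=\int_{\mathbb R^3}|f(x,y,z+t)-f(x,y,z)|,$$
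$$B_q(f)=\left(\int_0^\infty\Big(\frac{\omega_f(t)}{\sqrt t}\Big)^q\,\frac{dt}t\right)^{1/q}.$$
Here $|\nabla f|$ is the Euclidean norm, so $P(f)\le\int(|Xf|+|Yf|)\le\sqrt2\,P(f)$.

**Theorem.**

**(a)** Every $f\in C_c^\infty(\mathbb R^3)$ satisfies $B_4(f)\le 240\,P(f)$.

**(b)** For every $0<q<4$, the ratio $B_q(f)/P(f)$ is unbounded on $C_c^\infty(\mathbb R^3)\setminus\{0\}$.

### Previous results

With an unspecified constant, this is the main theorem of Naor and Young [NY22, Theorem 1.1]. It is a sharp quantitative form of the theorem of Cheeger and Kleiner [CK] that the Heisenberg group has no bi-Lipschitz embedding into $L_1$. The first quantitative form is due to Cheeger, Kleiner and Naor [CKN]. Analogous inequalities with $L_p(\mathbb R^3)$ in place of $L_1(\mathbb R^3)$ were proved by Austin, Naor and Tessera [ANT] for $p=2$ and by Lafforgue and Naor [LN] for $1<p<\infty$. In Heisenberg groups of dimension at least five, the $L_1$ inequality holds with $q=2$ [NY18].

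To my knowledge, the proof in [NY22] is the only previous proof of the theorem, or of (a) with any finite exponent. It reduces (a) to intrinsic Lipschitz graphs by the corona decomposition of [NY18]. It then constructs a second, foliated, corona decomposition of each graph, using a stability theory for nearly monotone sets that includes a compactness argument. Later work on the exponent $4$, such as [CLY], also uses these decompositions. For (b), [NY22] builds a surface from bumps that follow its characteristic curves, and proves derivative and almost-orthogonality estimates along the resulting flows.

### What is new

We give new proofs of both parts, and an explicit constant in (a). Put $Z=[X,Y]=-\partial_z$ and $\Delta=X^2+Y^2$. The main step is that
$$\partial_\tau u=Z^2u+\kappa(\tau)^2\Delta u\qquad\Longrightarrow\qquad \frac{d}{d\tau}P(u)+\kappa^3\|Zu\|_1\le4\kappa^4P(u).$$
This takes two integrations by parts. Since $\kappa$ is at our disposal, (a) then follows from the duality between $L_{4/3}$ and $L_4$. No surfaces, decompositions or compactness arguments are used. Beyond basic real analysis, the only input is the existence of the heat kernel of $\Delta$.

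For (b) we keep Naor and Young's idea of superposing $\varepsilon^{-4}$ layers of bumps of dimensions $r/\varepsilon\times\varepsilon r\times r^2$. We add the bumps to a function rather than to a surface. The cost of a layer is then controlled by the inequality $\sqrt{A^2+B^2}\le A+B^2/(2A)$, and no estimates between different layers are needed.

Several other ingredients have precedents. A semigroup in the vertical direction is used in [LN]. The commutation formula (8) below appears in [BBBC, §5.2]. Absorbing its error term by vertical derivatives is in the spirit of Baudoin and Garofalo [BG]. Lemma 2 is a form of Kato's inequality. The identities (6) are related to the structure equations for surfaces in [CHMY].

We do not reprove the other results of [NY22], such as the existence of foliated corona decompositions or the optimal embedding of word balls into $\ell_1$.

## 2. Preliminaries

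The fields $X,Y,Z$ are divergence free, and $Z$ commutes with $X$ and $Y$. All three are left invariant for the group law
$$(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'+\tfrac12(yx'-xy')\big).$$
Lebesgue measure is invariant under left and right translations. We write $\|\cdot\|_1$ for the norm of $L_1(\mathbb R^3)$ and $\mathcal S$ for the real Schwartz space on $\mathbb R^3$.

**Vertical smoothing.** Let $G_\tau=e^{\tau Z^2}$ be convolution in $z$ with $(4\pi\tau)^{-1/2}e^{-z^2/4\tau}$. The derivative of this kernel has $L_1$ norm $(\pi\tau)^{-1/2}$, so
$$\|ZG_\tau f\|_1\le\tau^{-1/2}\|f\|_1.\tag{1}$$

**Horizontal smoothing.** We use the following standard fact [FS, Propositions 1.68 and 1.74]. There is a nonnegative $h_1\in\mathcal S$, with $\int h_1=1$ and $h_1(g^{-1})=h_1(g)$, such that
$$h_s(x,y,z)=s^{-2}h_1\big(x/\sqrt s,\,y/\sqrt s,\,z/s\big)$$
solves $\partial_sh_s=\Delta h_s$ for $s>0$. For $f\in\mathcal S$ put $H_0f=f$ and
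$$H_sf(p)=\int f(pg)h_s(g)\,dg=\int f(g)h_s(g^{-1}p)\,dg.$$
Since the group law is polynomial, $s\mapsto H_sf$ is a continuous curve in $\mathcal S$ for $s\ge 0$ and is smooth for $s>0$. It satisfies $\partial_sH_sf=\Delta H_sf$, so it is $C^1$ up to $s=0$. The operator $G_\tau$ commutes with $X,Y,Z$ and $H_s$, because vertical translations do.

We need the usual estimate
$$\|H_sf-f\|_1\le6\sqrt s\,P(f).\tag{2}$$
To prove it, note that $\rho(g)=\int|f(pg)-f(p)|\,dp$ satisfies $\rho(gg')\le\rho(g)+\rho(g')$. Integration along horizontal lines gives $\rho(x,y,0)\le\sqrt{x^2+y^2}\,P(f)$. The element $(0,0,z)$ is the commutator of $(\sqrt{|z|},0,0)$ and $(0,\pm\sqrt{|z|},0)$. Therefore
$$\rho(x,y,z)\le\big(\sqrt{x^2+y^2}+4\sqrt{|z|}\big)P(f).$$
Since $\Delta(x^2+y^2)=4$ and $\Delta z^2=(x^2+y^2)/2$, the heat equation gives $\int(x^2+y^2)h_s=4s$ and $\int z^2h_s=s^2$. By Jensen's inequality, $\int\rho\,h_s\le(2\sqrt s+4\sqrt s)P(f)$, which proves (2).

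## 3. The differential inequality

For $u\in\mathcal S$ write the horizontal gradient in polar form:
$$w=Xu+iYu=me^{i\theta},\qquad m=|\nabla u|,\qquad \Omega=\{m>0\}.$$
The angle $\theta$ is defined only locally on $\Omega$. Its derivatives are well defined on all of $\Omega$, because
$$m\,V\theta=\operatorname{Im}(e^{-i\theta}Vw)\qquad\text{for }V\in\{X,Y,Z\}.\tag{3}$$
In particular, $m|V\theta|\le|Vw|$ is integrable on $\Omega$.

The first lemma says that $Zu$ can be large only if the direction of $\nabla u$ varies.

**Lemma 1.** For every $u\in\mathcal S$ and every number $\kappa>0$,
$$\|Zu\|_1\le\int_\Omega m\Big(\frac32\kappa+\frac{|Z\theta|}{\kappa}+|\nabla\theta|\Big).\tag{4}$$

*Proof.* Put $a=Zu$. On $\Omega$ define the vector fields
$$N=\cos\theta\,X+\sin\theta\,Y,\qquad T=-\sin\theta\,X+\cos\theta\,Y.$$
Since $a=XYu-YXu$, integration by parts gives, for every $\eta\in\mathcal S$,
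$$\int\eta a=\int(Xu\,Y\eta-Yu\,X\eta)=\int_\Omega m\,T\eta.\tag{5}$$
On $\Omega$ we have the two identities
$$Ta=m\,Z\theta,\qquad Tm=m\,N\theta-a.\tag{6}$$
The first holds because $Z$ commutes with $X$ and $Y$, so that $Ta=\operatorname{Im}(e^{-i\theta}Zw)$. The second is the expansion of $a=X(m\sin\theta)-Y(m\cos\theta)$.

For $\delta>0$ let
$$W=\sqrt{\delta^2+\kappa^2m^2+a^2},\qquad \eta=a/W.$$
Then $\eta\in\mathcal S$, since $a$ and $m^2$ belong to $\mathcal S$. By (6),
$$T\eta=\frac{(W^2-a^2)\,Ta-\kappa^2am\,Tm}{W^3}
=\frac{(W^2-a^2)\,m\,Z\theta+\kappa^2ma^2-\kappa^2m^2a\,N\theta}{W^3}.$$
Using $\kappa m\le W$, $|a|\le W$ and $2\kappa m|a|\le W^2$, we get
$$|T\eta|\le\frac{|Z\theta|}\kappa+\frac\kappa2+|\nabla\theta|.$$
Insert this bound into (5) and let $\delta\downarrow0$. The function $\eta a$ increases to $a^2/\sqrt{\kappa^2m^2+a^2}$, read as $0$ where $a=0$. This limit is at least $|a|-\kappa m$, and (4) follows. ∎

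The second lemma says that diffusion decreases $\int|w|$ when the direction of $w$ varies.

**Lemma 2.** For every $u\in\mathcal S$ and $V\in\{X,Y,Z\}$,
$$\int_\Omega\operatorname{Re}(e^{-i\theta}V^2w)\le-\int_\Omega m\,(V\theta)^2.\tag{7}$$

*Proof.* Let $m_\delta=\sqrt{m^2+\delta^2}$. Integrate by parts, and then use $m_\delta^2|Vw|^2\ge|\bar w\,Vw|^2$:
$$-\int\operatorname{Re}\Big(\frac{\bar w}{m_\delta}V^2w\Big)
=\int\frac{m_\delta^2|Vw|^2-\big(\operatorname{Re}(\bar w\,Vw)\big)^2}{m_\delta^3}
\ge\int\frac{\big(\operatorname{Im}(\bar w\,Vw)\big)^2}{m_\delta^3}.$$
By (3), the last integral equals $\int_\Omega m^4m_\delta^{-3}(V\theta)^2$. Let $\delta\downarrow0$, using dominated convergence on the left and monotone convergence on the right. ∎

**Proposition 3.** Let $\kappa:[0,\infty)\to(0,\infty)$ be continuous. Let $(u_\tau)_{\tau\ge0}$ be a $C^1$ curve in $\mathcal S$ with $\partial_\tau u=Z^2u+\kappa(\tau)^2\Delta u$. Then $P(u_\tau)$ is locally absolutely continuous, and for almost every $\tau$,
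$$\frac d{d\tau}P(u_\tau)+\kappa(\tau)^3\|Zu_\tau\|_1\le4\kappa(\tau)^4P(u_\tau).$$

*Proof.* From $[X,Y]=Z$ we get $X\Delta=\Delta X+2ZY$ and $Y\Delta=\Delta Y-2ZX$. Equivalently,
$$(X+iY)\Delta=(\Delta-2iZ)(X+iY).\tag{8}$$
Hence
$$\partial_\tau w=Z^2w+\kappa^2\Delta w-2i\kappa^2Zw.$$
At each point of $\mathbb R^3$, the function $\tau\mapsto|w|$ is locally Lipschitz. Its derivative is $\operatorname{Re}(e^{-i\theta}\partial_\tau w)$ when $w\ne0$. When $w=0$ the derivative vanishes if it exists, since $|w|$ is then at a minimum. By Fubini's theorem, $P(u_\tau)$ is locally absolutely continuous with derivative $\int_\Omega\operatorname{Re}(e^{-i\theta}\partial_\tau w)$. Lemma 2 and (3) now give
$$\frac d{d\tau}P(u_\tau)\le\int_\Omega m\Big(-(Z\theta)^2-\kappa^2|\nabla\theta|^2+2\kappa^2Z\theta\Big).$$
Adding $\kappa^3$ times (4), we obtain
$$\frac d{d\tau}P(u_\tau)+\kappa^3\|Zu_\tau\|_1
\le\int_\Omega m\Big(\tfrac32\kappa^4+\big[3\kappa^2|Z\theta|-(Z\theta)^2\big]+\big[\kappa^3|\nabla\theta|-\kappa^2|\nabla\theta|^2\big]\Big).$$
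The two brackets are at most $\frac94\kappa^4$ and $\frac14\kappa^4$, respectively, and $\frac32+\frac94+\frac14=4$. ∎

## 4. Proof of (a)

We may assume $f\ne0$. Then $P(f)>0$, and we normalize so that $P(f)=1$. In this section $\|\cdot\|_{L_p}$ denotes the norm of $L_p((0,\infty),d\tau)$. Define
$$c(\tau)=\|ZG_\tau f\|_1.$$
This function is continuous on $[0,\infty)$. It is positive, as one sees by taking the Fourier transform. It is at most $\|Zf\|_1$, and by (1) it is at most $\tau^{-1/2}\|f\|_1$. Thus $0<\|c\|_{L_4}<\infty$.

**Step 1: $\|c\|_{L_4}\le14$.** Set
$$\kappa(\tau)=\frac{c(\tau)}{\sqrt2\,\|c\|_{L_4}},\qquad s(\tau)=\int_0^\tau\kappa^2,\qquad u_\tau=G_\tau H_{s(\tau)}f.$$
Then $\int_0^\infty\kappa^4=\frac14$, $u_0=f$, and Proposition 3 applies. Multiply its conclusion by the integrating factor $\exp(-4\int_0^\tau\kappa^4)$, which lies in $[1/e,1]$, and integrate. This gives
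$$\int_0^\infty\kappa^3\|Zu_\tau\|_1\,d\tau\le e.\tag{9}$$

Next we remove the horizontal smoothing. By (1) and (2),
$$c(\tau)\le\|Zu_\tau\|_1+\|ZG_\tau(f-H_{s(\tau)}f)\|_1\le\|Zu_\tau\|_1+6\sqrt{s(\tau)/\tau}.\tag{10}$$
Since $s(\tau)/\tau=\int_0^1\kappa(\lambda\tau)^2\,d\lambda$, Minkowski's inequality gives
$$\|s(\tau)/\tau\|_{L_2}\le\|\kappa^2\|_{L_2}\int_0^1\lambda^{-1/2}\,d\lambda=1.$$
Multiply (10) by $\kappa^3$ and integrate. By (9) and Hölder's inequality,
$$2^{-3/2}\|c\|_{L_4}=\int_0^\infty\kappa^3c\;\le\; e+6\,\|\kappa\|_{L_4}^3\,\|s(\tau)/\tau\|_{L_2}^{1/2}\;\le\; e+6\cdot2^{-3/2}.$$
Hence $\|c\|_{L_4}\le2^{3/2}e+6<14$.

**Step 2: $B_4(f)\le17\|c\|_{L_4}$.** This is the standard comparison between two descriptions of a Besov norm. We have
$$G_{2\tau}f-f=2\int_0^\tau ZG_\sigma(ZG_\sigma f)\,d\sigma,$$
so (1) gives $\|G_{2\tau}f-f\|_1\le2\int_0^\tau\sigma^{-1/2}c(\sigma)\,d\sigma$. For every $g\in\mathcal S$,
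$$\omega_f(t)\le t\|Zg\|_1+2\|f-g\|_1.$$
Taking $t=\sqrt\tau$ and $g=G_{2\tau}f$ yields
$$\frac{\omega_f(\sqrt\tau)}{\sqrt\tau}\le c(2\tau)+4\int_0^1\lambda^{-1/2}c(\lambda\tau)\,d\lambda.$$
By the substitution $t=\sqrt\tau$ and Minkowski's inequality,
$$2^{1/4}B_4(f)=\Big\|\frac{\omega_f(\sqrt\tau)}{\sqrt\tau}\Big\|_{L_4}\le\Big(1+4\int_0^1\lambda^{-3/4}\,d\lambda\Big)\|c\|_{L_4}=17\|c\|_{L_4}.$$

The two steps give $B_4(f)\le17\cdot14<240$. ∎

## 5. Proof of (b)

The next lemma creates vertical variation of relative size $\varepsilon$ at any sufficiently small scale, at a relative cost of $\varepsilon^4$ in $P$.

**Lemma 4.** There is a universal constant $b>0$ with the following property. Let $0\ne f\in C_c^\infty(\mathbb R^3)$ and $0<\varepsilon\le1$. There are functions $f_r\in C_c^\infty(\mathbb R^3)$ such that, for all sufficiently small $r>0$:

1. $\|f_r-f\|_1=O(r)$;
2. $P(f)-O(r)\le P(f_r)\le(1+\varepsilon^4)P(f)$;
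3. $\omega_{f_r}(t)\ge b\,\varepsilon\,P(f)\sqrt t$ for all $t\in[r^2,2r^2]$.

The implicit constants and the threshold for $r$ may depend on $f$ and $\varepsilon$.

*Proof.* **The profile.** Fix a nonzero $\chi\in C_c^\infty((-\frac12,\frac12))$ with $0\le\chi\le\frac14$ and $|\chi'|\le\frac14$. Put $b=\frac18\int\chi$ and
$$\beta(x,y,z)=\sum_{k\in\mathbb Z}\chi(y-k)\sin\big(z+\tfrac12xy-kx\big).$$
The summands have disjoint supports. Applying $X$ to the phase $z+\frac12xy-kx$ gives $y-k$, and applying $Y$ gives $0$. Therefore $|\beta|,|X\beta|,|Y\beta|\le\frac14$.

**The perturbation.** Let $m=|\nabla f|$, and let $\nu=\nabla f/m$ on the open set $\{m>0\}$. Both are smooth on that set. Choose finitely many functions $\phi_j\in C_c^\infty(\{m>0\})$ with disjoint supports, and unit vectors $n_j\in\mathbb R^2$, such that
$$0\le\phi_j\le m,\qquad \sum_j\int\phi_j\ge\tfrac12P(f),\qquad |\nu-n_j|\le\varepsilon^2\ \text{ on }\operatorname{supp}\phi_j.$$
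To do so, take finitely many small disjoint open cubes in $\{m>0\}$ that carry most of $\int m$, and multiply $m$ by a cutoff function in each cube. These choices do not depend on $r$.

Write points as $(v,z)$ with $v\in\mathbb R^2$, and put $(\xi_1,\xi_2)^\perp=(\xi_2,-\xi_1)$. Define
$$\Lambda_j(v,z)=\Big(\frac{\varepsilon\,n_j^\perp\cdot v}{r},\ \frac{n_j\cdot v}{\varepsilon r},\ \frac z{r^2}\Big),\qquad g_j=\varepsilon r\,\beta\circ\Lambda_j,\qquad f_r=f+\sum_j\phi_jg_j.$$
Since $|g_j|\le r$, assertion 1 holds.

**Horizontal variation.** The linear map $\Lambda_j$ is a group automorphism, because its action on $v$ has determinant $r^{-2}$. The chain rule therefore gives
$$\nabla g_j=\varepsilon^2\big((X\beta)\circ\Lambda_j\big)\,n_j^\perp+\big((Y\beta)\circ\Lambda_j\big)\,n_j.$$
On $\operatorname{supp}\phi_j$ it follows that $|\nu\cdot\nabla g_j|\le\frac12$ and $|\nu^\perp\cdot\nabla g_j|\le\frac12\varepsilon^2$.

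Let $F=\nabla f+\sum_j\phi_j\nabla g_j$. Then $\nabla f_r-F=\sum_jg_j\nabla\phi_j$ has $L_1$ norm $O(r)$. The field $F$ vanishes where $m=0$. Elsewhere $F=A\nu+B\nu^\perp$, where
$$A=m+\sum_j\phi_j\,\nu\cdot\nabla g_j\ge\tfrac12m,\qquad |B|\le\tfrac12\varepsilon^2m.$$
Consequently
$$A\le|F|\le A+\frac{B^2}{2A}\le A+\tfrac14\varepsilon^4m.$$
Each $\phi_j\nu$ is smooth, compactly supported and independent of $r$. Integration by parts thus gives $\int\phi_j\,\nu\cdot\nabla g_j=O(r)$, so $\int_{\{m>0\}}A=P(f)+O(r)$. Hence
$$P(f)-O(r)\le P(f_r)\le\big(1+\tfrac14\varepsilon^4\big)P(f)+O(r),$$
which gives assertion 2 for small $r$.

**Vertical variation.** All estimates below are uniform in $t\in[r^2,2r^2]$. We have $\omega_f(t)=O(r^2)$ and $\omega_{\phi_j}(t)=O(r^2)$. Since the $\phi_j$ have disjoint supports,
$$\omega_{f_r}(t)=\sum_j\int\phi_j(v,z)\,|g_j(v,z+t)-g_j(v,z)|\,dv\,dz+O(r^2).\tag{11}$$
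Let $\bar\chi(y)=\sum_k\chi(y-k)$. Then
$$g_j(v,z)=\varepsilon r\,\bar\chi\Big(\frac{n_j\cdot v}{\varepsilon r}\Big)\sin\Big(\frac z{r^2}+\gamma\Big),$$
where $\gamma=\gamma_{j,r}(v)$ does not depend on $z$. The formula for a difference of sines and the inequality $2|\cos\alpha|\ge1+\cos2\alpha$ give
$$|g_j(v,z+t)-g_j(v,z)|\ge\varepsilon r\,\sin(\tfrac12)\;\bar\chi\Big(\frac{n_j\cdot v}{\varepsilon r}\Big)\Big[1+\cos\Big(\frac{2z+t}{r^2}+2\gamma\Big)\Big].$$
Integrate this against $\phi_j$. The cosine term contributes $O(r^3)$, by one integration by parts in $z$. Since $\bar\chi$ is periodic with mean $8b$, the Riemann–Lebesgue lemma gives
$$\int\phi_j\;\bar\chi\Big(\frac{n_j\cdot v}{\varepsilon r}\Big)\longrightarrow8b\int\phi_j\qquad(r\to0).$$
By (11),
$$\omega_{f_r}(t)\ge\varepsilon r\big(4\sin(\tfrac12)\,b\,P(f)-o(1)\big).$$
Assertion 3 follows, because $\sqrt t\le\sqrt2\,r$ and $4\sin(\frac12)>\sqrt2$. ∎

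**Iteration.** Fix an integer $K\ge1$ and put $\varepsilon=K^{-1/4}$. We construct $f^{(0)},\dots,f^{(K)}\in C_c^\infty(\mathbb R^3)$ and disjoint intervals $J_k=[r_k^2,2r_k^2]$, $1\le k\le K$, such that
$$\tfrac12<P(f^{(k)})\le\Big(1+\frac1K\Big)^k,\qquad \omega_{f^{(k)}}(t)>\tfrac12b\,\varepsilon\sqrt t\quad\text{for }t\in J_1\cup\dots\cup J_k.\tag{12}$$

Start with any $f^{(0)}$ with $P(f^{(0)})=1$. Given $f^{(k)}$, apply Lemma 4 to it, and let $f^{(k+1)}$ be the resulting function for a sufficiently small $r=r_{k+1}$. For small $r$, the interval $J_{k+1}$ is disjoint from the earlier ones. Assertion 2 gives the bounds on $P(f^{(k+1)})$, and assertion 3 gives the required inequality on $J_{k+1}$.

On the compact set $J_1\cup\dots\cup J_k$, the strict inequality in (12) holds with a positive margin, because $\omega_{f^{(k)}}$ is continuous. It therefore persists for small $r$, since
$$|\omega_{f^{(k+1)}}(t)-\omega_{f^{(k)}}(t)|\le2\|f^{(k+1)}-f^{(k)}\|_1=O(r).$$
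This completes the induction.

Each $J_k$ has measure $\log2$ with respect to $dt/t$. By (12),
$$P(f^{(K)})\le e,\qquad B_q(f^{(K)})\ge\tfrac12b\,K^{-1/4}(K\log2)^{1/q}.$$
For $0<q<4$ the last expression tends to infinity with $K$. This proves (b) and completes the proof of the theorem. ∎
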